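\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}

\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\begin{document}
\title{Topological degree and multiplicity of map germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{topological degree, multiplicity, Eisenbud--Levine--Teissier inequality, Petrovsky number, Dilworth number}
\subjclass[2020]{Primary: 13H15, 14P25; Secondary: 13E10, 58K45}

\begin{abstract}
The Eisenbud--Levine--Teissier inequality of 1977 bounds the topological degree of a map germ $(\R^n,0)\to(\R^n,0)$ of multiplicity $\mu$ by $\mu^{1-1/n}$. We find the asymptotically sharp form of this inequality in every dimension. The largest degree of a germ of multiplicity at most $\mu$ is $c_n\mu^{1-1/n}+O(\mu^{1-2/n})$, where $c_n=\frac2\pi\int_0^\infty(\frac{\sin t}{t})^n\,dt$. Thus the Petrovsky--Oleinik--Arnold bound for homogeneous maps holds, up to a term of lower order, for all germs of the same multiplicity. We deduce this from a bound for the number of generators of submodules of a module of finite length, with no grading assumed.
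\end{abstract}

\maketitle

\section*{Introduction}
In this paper we determine, to leading order, how large the topological degree of a real map germ can be in comparison with its multiplicity.

Let $n\ge2$ and let $f=(f_1,\ldots,f_n):(\R^n,0)\to(\R^n,0)$ be a smooth map germ. Its {\it local algebra} is $Q(f)=\R[[x_1,\ldots,x_n]]/(f_1,\ldots,f_n)$, and its {\it multiplicity} is $\mu(f)=\dim_\R Q(f)$. We always assume that $\mu(f)$ is finite. Then the origin is an isolated zero of $f$, and the {\it degree} $\deg f$ is the degree of $f/|f|$ on a small sphere, that is, the index of the vector field $f$. For an analytic germ, $\mu(f)$ counts the complex preimages of a nearby regular value, while $\deg f$ counts the real ones with signs. Eisenbud and Levine \cite[Theorem 2.1]{EL} proved that
\begin{equation}\label{equ-ELT}
|\deg f|\le\mu(f)^{1-1/n}.
\end{equation}
Their proof rests on the inequalities between mixed multiplicities which Teissier established in the appendix to their paper. For $n=2$ the complex power maps give equality in \eqref{equ-ELT}.

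A better bound is known for homogeneous maps. Suppose that all the $f_i$ are forms of degree $m$, so that $\mu(f)=m^n$. Then
\begin{equation}\label{equ-Petrovsky}
|\deg f|\le\Pi_n(m),
\end{equation}
where the {\it Petrovsky number} $\Pi_n(m)$ is the number of integral points of the cube $[0,m-1]^n$ with sum of coordinates $n(m-1)/2$. This is Arnold's form \cite{Arnold} of the Petrovsky--Oleinik inequality \cite{PO}, and Khovanskii \cite{Khovanskii} showed that it is sharp. For odd $m$ we have $\Pi_n(m)=c_nm^{n-1}+O(m^{n-2})$, where
$$c_n=\frac2\pi\int_0^\infty\Big(\frac{\sin t}{t}\Big)^n dt.$$
For example $c_2=1$, $c_3=3/4$, $c_4=2/3$ and $c_5=115/192$, while $c_n\sim\sqrt{6/(\pi n)}$ for large $n$.

So the exponent in \eqref{equ-ELT} is correct, but for $n\ge3$ these results only place the best asymptotic constant between $c_n$ and $1$. As far as we know, the upper estimate $1$ has not been improved since \cite{EL}. Our main result (Theorem \ref{th-main}) closes the gap. There is a constant $C_n$ such that every germ satisfies
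\begin{equation}\label{equ-main}
|\deg f|\le c_n\big(\mu(f)^{1/n}+C_n\big)^{n-1}.
\end{equation}
Consequently the largest degree of a germ of multiplicity at most $\mu$ is $c_n\mu^{1-1/n}+O(\mu^{1-2/n})$. We do not determine the exact maximum for a given $\mu$.

The inequality \eqref{equ-main} comes from commutative algebra. The {\it Dilworth number} $D(N)$ of a module $N$ of finite length is the largest number of generators needed by a submodule of $N$. It follows from \cite{EL} that $|\deg f|\le D(Q(f))$. In characteristic zero we bound $D(N)$ in terms of the length and the Betti numbers of $N$ (Theorem \ref{th-module}). For a local complete intersection the bound is the right-hand side of \eqref{equ-main}.

The proof has a combinatorial part and an algebraic part. The combinatorial part concerns the numbers of integral points in the parallel sections of the cube. The $k$-th difference of this sequence consists of $k+1$ lobes of alternating signs. The area of each lobe of the $(k+1)$-st difference is the sum of the heights of two adjacent lobes of the $k$-th difference, and the lobes of the $(n-1)$-st difference have heights $\binom{n-1}{i}$.

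In the algebraic part we construct modules which play the role of these lobes. We cut $n-1$ times by a generic {\it matrix} of linear forms. After $k$ cuts there are $k+1$ Koszul homology modules. Their lengths and Dilworth numbers, suitably normalized, satisfy the same relations as the areas and heights above, and after the last cut the Dilworth numbers are at most $\binom{n-1}{i}$. We then show that if none of these modules is higher than the corresponding lobe, then none of them is steeper either (Theorem \ref{th-comparison}). A module which reaches the height of its lobe must therefore have almost the same area.

Several ideas in this argument come from elsewhere. The comparison is modeled on Kolmogorov's comparison theorem for functions with a bounded higher derivative \cite{Kolmogorov}. Generic matrices compute the Dilworth number because of the theory of noncommutative rank, due to Cohn and developed in \cite{FR, IQS}. Differentiation with respect to the coefficients of a generic linear form, which we use in Proposition \ref{prop-filtrations}, is a device of Strano \cite{Strano} (see also \cite{Green}).

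Let us mention other related work. The Dilworth number of a ring was introduced by Watanabe \cite{Watanabe}. For a monomial complete intersection it equals the maximum of the Hilbert function. For graded complete intersections the same equality, called the Sperner property, is a consequence of the weak Lefschetz property, proved for three variables in \cite{HMNW}, and also of the Eisenbud--Green--Harris conjecture \cite{HWW}. These arguments need a grading, which $Q(f)$ does not have in general. The inequality \eqref{equ-ELT} has also reappeared in $\mathbb{A}^1$-homotopy theory, where the local degree is a quadratic form \cite{KW}. Quick, Strand and Wilson \cite{QSW} ask how many hyperbolic summands such a form must have. They classify the forms of rank at most $7$ and raise the possibility of tightening the bounds of \cite{EL}. Gradient maps of small multiplicity are treated in \cite{CHLW}. Corollary \ref{cor-forms} gives the asymptotic answer over ordered fields, for each fixed number of variables.

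The paper is arranged as follows. Section \ref{sec-degree} recalls the relation between the degree and the Dilworth number. Section \ref{sec-cube} describes the lobes. Sections \ref{sec-matrices} and \ref{sec-sections} introduce generic matrices and the modules obtained from them, and Section \ref{sec-comparison} contains the comparison theorem. The main results are proved in Section \ref{sec-main}. All constants implied by the symbol $O$ depend only on $n$.

\section{Topological degree and the Dilworth number}\label{sec-degree}
Let $K$ be a field of characteristic zero, $S=K[x_1,\ldots,x_n]$ and $\m=(x_1,\ldots,x_n)$. By a {\it module of finite length} we mean an $S$-module $H$ which has finite dimension $\ell(H)$ over $K$ and is annihilated by a power of $\m$.

\begin{Def}
A {\it layer} in $H$ is a pair of submodules $V\subset U\subset H$ with $\m U\subset V$. Its {\it type} is the triple
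$$(u,v,w)=\big(\ell(H/U),\ \ell(U/V),\ \ell(V)\big).$$
The {\it Dilworth number} $D(H)$ is the largest value of $v$ among all layers. Equivalently, it is the maximum of $\ell(U/\m U)$ over all submodules $U$.
\end{Def}

Let $Q=K[[x_1,\ldots,x_n]]/(f_1,\ldots,f_n)$ be nonzero and of finite length. Its socle is spanned by the Jacobian determinant of the $f_i$. Choose a linear function $\varphi:Q\to K$ whose value on the Jacobian is $\ell(Q)$. The symmetric bilinear form $\varphi(ab)$ on $Q$ is nondegenerate. It is called the {\it Eisenbud--Khimshiashvili--Levine form}, or {\it EKL form}.

\begin{Th}[\cite{EL, Khimshiashvili}]\label{th-signature}
For a real germ $f$ of finite multiplicity, $\deg f$ is the signature of the EKL form on $Q(f)$.
\end{Th}

The next observation is also essentially in \cite{EL}.

\begin{Prop}\label{prop-anisotropic}
The anisotropic part of the EKL form on $Q$ has dimension at most $D(Q)$. In particular $|\deg f|\le D(Q(f))$ for a real germ $f$.
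\end{Prop}
\begin{proof}
Let $V$ be maximal among the totally isotropic ideals of $Q$. Then $U=V^\perp$ is an ideal, and the induced form on $W=U/V$ is Witt equivalent to the form on $Q$. Suppose that $\m W\ne0$, and take the largest $j\ge1$ with $\m^jW\neq0$. Since $2j\ge j+1$, the submodule $\m^jW$ is totally isotropic, which contradicts the choice of $V$. So $V\subset U$ is a layer and $\dim W\le D(Q)$.
\end{proof}

\section{Integral points in sections of a cube}\label{sec-cube}
Fix an integer $m\ge2$. For $0\le k\le n-1$ define a function $h_k$ on the integers by
$$\sum_t h_k(t)q^t=\frac{(1-q^m)^n}{(1-q)^{n-k}}.$$
Thus $h_0(t)$ is the number of integral points of $[0,m-1]^n$ with sum of coordinates $t$, and $h_{k+1}(t)=h_k(t)-h_k(t-1)$. The function $h_k$ vanishes outside $[0,nm-n+k]$, and hence outside $T=\{0,\ldots,nm-1\}$. If $0\le a\le n-1$ and $am\le t<(a+1)m$, then
\begin{equation}\label{equ-hk}
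h_k(t)=\sum_{j=0}^a(-1)^j\binom nj\binom{t-jm+n-k-1}{n-k-1}.
\end{equation}
This is a polynomial in $t$ of degree $n-k-1$, with leading coefficient $(-1)^a\binom{n-1}{a}/(n-k-1)!$. In particular, $h_k$ has at most $n^2$ zeros in $T$.

\begin{Prop}\label{prop-lobes}
For each $k$ one can partition $T$ into consecutive intervals $J_{k,0},\ldots,J_{k,k}$ such that $(-1)^ih_k\ge0$ on $J_{k,i}$, the numbers
$$P_{k,i}=\max_{t\in J_{k,i}}|h_k(t)|,\qquad \Lambda_{k,i}=\sum_{t\in J_{k,i}}|h_k(t)|$$
are positive, and the following hold.
\begin{itemize}
\item[(i)] On $J_{n-1,i}$ the function $|h_{n-1}|$ is constant and equal to $\binom{n-1}{i}$.
\item[(ii)] Let $k\le n-2$. Put $p_{-1}=-1$ and $p_i=\max J_{k+1,i}$ for $0\le i\le k+1$. Then $(-1)^ih_k$ is nondecreasing on $[p_{i-1},p_i]$ and vanishes at $p_{-1}$ and $p_{k+1}$. For $0\le i\le k$ we have $p_i\in J_{k,i}$ and $|h_k(p_i)|=P_{k,i}$.
\item[(iii)] $\Lambda_{0,0}=m^n$ and $\Lambda_{k+1,i}=P_{k,i-1}+P_{k,i}$, where we set $P_{k,-1}=P_{k,k+1}=0$.
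\end{itemize}
\end{Prop}
\begin{proof}
Take $J_{n-1,i}=\{im,\ldots,(i+1)m-1\}$. Then (i) follows from \eqref{equ-hk}. Now let $k\le n-2$ and suppose that the partition for $k+1$ has been constructed. The monotonicity and vanishing in (ii) are immediate.

Call a maximal interval on which $h_k$ is nonzero and of constant sign a {\it run}. The generating polynomial of $h_k$ is divisible by $(1-q)^k$, so $h_k$ is orthogonal to all polynomials in $t$ of degree less than $k$. Hence it changes sign at least $k$ times, and there are at least $k+1$ runs.

Take a point in a run of sign $\varepsilon$. It lies between two consecutive points $p_j$, and one of these two has $(-1)^j=\varepsilon$. As we move towards that one, $\varepsilon h_k$ does not decrease. So this $p_j$ lies in the same run, and in particular $0\le j\le k$. It follows that there are exactly $k+1$ runs, that the $i$-th run has sign $(-1)^i$, and that $|h_k|$ attains its maximum on this run at $p_i$. We obtain the $J_{k,i}$ by attaching the zeros of $h_k$ to neighboring runs. This proves (ii). Summing $h_{k+1}$ over $J_{k+1,i}$ gives (iii).
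\end{proof}

We call the restriction of $|h_k|$ to $J_{k,i}$ a {\it lobe}, of {\it height} $P_{k,i}$ and {\it area} $\Lambda_{k,i}$.

\begin{Ex}
For $n=m=3$ the values of the $h_k$ on $T$ are
$$\begin{array}{c|rrrrrrrrr}
h_0&1&3&6&7&6&3&1&0&0\\
h_1&1&2&3&1&-1&-3&-2&-1&0\\
h_2&1&1&1&-2&-2&-2&1&1&1
\end{array}$$
Both lobes of $h_1$ have area $7$ and height $3$. The lobes of $h_2$ have areas $3$, $3+3$ and $3$.
\end{Ex}

\begin{Prop}\label{prop-asymptotics}
For $0\le i\le k\le n-2$ there are constants $\beta_{k,i}>0$, independent of $m$, such that
$$P_{k,i}=\beta_{k,i}\,m^{n-1-k}\big(1+O(1/m)\big).$$
Moreover $\beta_{0,0}=c_n$.
\end{Prop}
\begin{proof}
Let
$$B(x)=\frac1{(n-1)!}\sum_{j=0}^n(-1)^j\binom nj\max(x-j,0)^{n-1}$$
be the $n$-fold convolution of the indicator function of $[0,1]$. For $k\le n-2$ the derivative $B^{(k)}$ is Lipschitz, and \eqref{equ-hk} gives, uniformly in $t$,
\begin{equation}\label{equ-spline}
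h_k(t)=m^{n-1-k}\big(B^{(k)}(t/m)+O(1/m)\big).
\end{equation}
The function $B^{(n-1)}$ equals $(-1)^i\binom{n-1}i$ on $(i,i+1)$. For $k\le n-2$ the function $B^{(k)}$ vanishes outside $(0,n)$ and is orthogonal to the polynomials of degree less than $k$. So the proof of Proposition \ref{prop-lobes} applies, and $B^{(k)}$ has exactly $k+1$ runs, with signs $(-1)^i$. Let $\beta_{k,i}$ be the maximum of $|B^{(k)}|$ on the $i$-th run, attained at $\xi_i$.

For either of the functions $h_k$ and $B^{(k)}$, if it has signs $+,-,+,\ldots$ at $k+1$ increasing points, then the $i$-th point lies in the $i$-th run. Let $m$ be large. Applying this remark to $h_k$ and the points $\lfloor m\xi_i\rfloor$, we get $P_{k,i}\ge m^{n-1-k}(\beta_{k,i}-O(1/m))$. By this estimate and \eqref{equ-spline}, the remark also applies to $B^{(k)}$ and the points $p_i/m$, which gives the opposite estimate.

Finally, $B$ is unimodal and symmetric about $n/2$. So $\beta_{0,0}=B(n/2)$, and this equals $c_n$ by Fourier inversion.
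\end{proof}

\section{Generic matrices of linear forms}\label{sec-matrices}
Fix $r\ge1$. Let $A_1,\ldots,A_n$ be $r\times r$ matrices whose entries are independent indeterminates, and let $K'$ be the field which these entries generate over $K$. For an $S$-module $H$ put
$$H'=(K'\otimes_KH)^{\oplus r}.$$
This is an exact functor to modules over $K'[x_1,\ldots,x_n]$. Lengths of such modules are dimensions over $K'$. The {\it generic matrix}
$$X=x_1A_1+\cdots+x_nA_n$$
acts as an endomorphism of every $H'$, compatibly with homomorphisms of $S$-modules.

We use the following description of noncommutative rank (see \cite{FR, IQS}).

\begin{Th}\label{th-ncrank}
Let $T_1,\ldots,T_n$ be endomorphisms of a finite dimensional vector space $W$ over an infinite field, and let $\delta$ be the maximum of $\dim U-\dim\sum_lT_lU$ over all subspaces $U\subset W$. Then for some $r_0\geq 1$ there are $r_0\times r_0$ matrices $Y_1,\ldots,Y_n$ over this field such that $\sum_lT_l\otimes Y_l$ has corank $r_0\delta$.
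\end{Th}

\begin{Prop}\label{prop-Dilworth}
Let $H$ have finite length. If $r$ is sufficiently divisible, then the kernel and the cokernel of $X$ on $H'$ both have length $rD(H)$.
\end{Prop}
\begin{proof}
For a subspace $U\subset H$ put $\delta(U)=\dim U-\dim\sum_lx_lU$. We have
$$\delta(U_1+U_2)+\delta(U_1\cap U_2)\ge\delta(U_1)+\delta(U_2).$$
Hence there is a largest subspace on which $\delta$ attains its maximum. The invertible operators $1+x_l$ preserve the function $\delta$, so they preserve this subspace, which is therefore a submodule. For a submodule $U$ we have $\delta(U)=\ell(U/\m U)$. Thus $\max\delta=D(H)$.

Since $X$ maps $U'$ into $(\m U)'$, its corank is at least $rD(H)$. If $r$ is a multiple of the number $r_0$ in Theorem \ref{th-ncrank}, then $X$ has a block diagonal specialization of corank $rD(H)$. This gives the opposite inequality.
\end{proof}

The next statement holds for every $r$. It is here that the characteristic matters.

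\begin{Prop}\label{prop-filtrations}
Let $L$ be an $S$-module of finite length, and consider the action of $X$ on $L'$. For $j\ge0$ put
$$G_j=(\ker X^j+XL')/XL',\qquad E_j=\ker X\cap X^jL'.$$
\begin{itemize}
\item[(i)] The modules $(\coker X)/G_j$ and $E_j$ have the same length as $X^jL'/X^{j+1}L'$.
\item[(ii)] For $j\ge1$ we have $\m G_j\subset G_{j-1}$ and $\m E_{j-1}\subset E_j$.
\end{itemize}
\end{Prop}
\begin{proof}
The map $X^j$ induces an isomorphism from $L'/(\ker X^j+XL')$ onto $X^jL'/X^{j+1}L'$. The latter module and $E_j$ are the cokernel and the kernel of $X$ on $X^jL'$. This proves (i).

Fix $l$, and let $\partial$ be the derivation of $K'$ over $K$ which is the sum of the partial derivatives with respect to the diagonal entries of $A_l$. It acts on $L'$ through the coefficients, and $\partial(Xg)=x_lg+X\partial g$. Differentiating a relation $X^jg=0$ we obtain
$$jx_lX^{j-1}g+X^j\partial g=0.$$
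This shows that $jx_lg+X\partial g\in\ker X^{j-1}$, whence $x_lG_j\subset G_{j-1}$. It also shows that $x_lX^{j-1}g\in X^jL'$. Every element of $E_{j-1}$ has the form $X^{j-1}g$ with $X^jg=0$, so $x_lE_{j-1}\subset E_j$.
\end{proof}

\section{Iterated sections of a module}\label{sec-sections}
Let $N\ne0$ be an $S$-module of finite length, with Betti numbers $b_i=\dim_K\Tor_i^S(N,K)$.

\begin{Def}\label{def-z}
Put $z_i=b_i-b_{i-1}+\cdots+(-1)^ib_0$ and
$$z=z(N)=\max_{0\le i\le n-1}\ z_i\Big/\binom{n-1}{i}.$$
\end{Def}

\begin{Ex}\label{ex-ci}
If $N=K[[x_1,\ldots,x_n]]/(f_1,\ldots,f_n)$, then the Koszul complex gives $b_i=\binom ni$. Hence $z_i=\binom{n-1}i$ and $z(N)=1$.
\end{Ex}

For $0\le k\le n-1$ we now construct a field $K_k\supset K$, a positive integer $e_k$, and a graded Cohen--Macaulay module $M_k$ over $S_k=K_k[x_1,\ldots,x_n]$ with Hilbert series $e_k/(1-q)^{n-k}$. We put
$$H_{k,i}=\Tor_i^S(N,M_k).$$
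This is an $S_k$-module of finite length. It is zero unless $0\le i\le k$, because $M_k$ has projective dimension $k$ over $S_k$.

Start with $K_0=K$, $e_0=1$ and $M_0=S$, so that $H_{0,0}=N$. Suppose that $M_k$ has been constructed and $k\le n-2$. We apply Section \ref{sec-matrices} over the field $K_k$, choosing $r$ such that Proposition \ref{prop-Dilworth} holds for all the $H_{k,i}$. Put
$$K_{k+1}=K_k',\qquad e_{k+1}=re_k,\qquad M_{k+1}=M_k'/XM_k'.$$
Some linear form $x$ is a nonzerodivisor on $M_k$, and $X$ specializes to $x$ times the identity matrix. So $X$ is injective on each graded piece of $M_k'$. Therefore $M_{k+1}$ has the required Hilbert series, and it is Cohen--Macaulay by the depth lemma.

\begin{Def}
The {\it normalized length} of an $S_k$-module $H$ of finite length is
$$|H|=\frac{\dim_{K_k}H}{z\,e_k}.$$
The {\it normalized type} of a layer is defined using normalized lengths. We also put $D_{k,i}=D(H_{k,i})/(ze_k)$.
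\end{Def}

Note that $|H'|=|H|$. The following is the algebraic counterpart of parts (iii) and (i) of Proposition \ref{prop-lobes}.

\begin{Prop}\label{prop-sections}
\begin{itemize}
\item[(i)] For $k\le n-2$ there is an exact sequence
\begin{equation}\label{equ-exact}
0\to\coker(X\mid H_{k,i}')\to H_{k+1,i}\to\ker(X\mid H_{k,i-1}')\to0,
\end{equation}
whose outer terms have normalized lengths $D_{k,i}$ and $D_{k,i-1}$. In particular $|H_{k+1,i}|=D_{k,i-1}+D_{k,i}$.
\item[(ii)] $D_{n-1,i}\le\binom{n-1}i$ for all $i$.
\end{itemize}
\end{Prop}
\begin{proof}
Part (i) follows from Proposition \ref{prop-Dilworth} and the long exact sequence of $\Tor$ for $0\to M_k'\to M_k'\to M_{k+1}\to0$.

For (ii), let $M$ be the localization of $M_{n-1}$ at the origin, and let $x$ be a linear form which is a nonzerodivisor on $M_{n-1}$. For a subquotient $Z$ of a finite direct sum of copies of $M$, consider the multiplicity
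$$e(Z)=\ell(Z/xZ)-\ell(0:_Zx),$$
with lengths taken over $K_{n-1}$. It is nonnegative, additive in exact sequences, and zero on modules of finite length. Also $e(M)=e_{n-1}$.

Let $F_\bullet$ be a minimal free resolution of $N$ over $S_\m$, and let $Z_i\subset F_i\otimes M$ be the module of cycles. The homology modules $H_{n-1,i}$ of $F_\bullet\otimes M$ have finite length. Hence $e(Z_i)+e(Z_{i-1})=b_ie_{n-1}$, and so $e(Z_i)=z_ie_{n-1}$. Any submodule of $H_{n-1,i}$ is the image of a submodule $Z\subset Z_i$. As $x$ is a nonzerodivisor on $Z$, we get
$$\ell(Z/\m Z)\le\ell(Z/xZ)=e(Z)\le z_ie_{n-1}\le ze_{n-1}\binom{n-1}{i}.\qedhere$$
\end{proof}

\section{A comparison theorem}\label{sec-comparison}
We keep the notation of Sections \ref{sec-cube} and \ref{sec-sections}, for an arbitrary integer $m\ge2$. For $t\in J_{k,i}$ put
$$\Lambda^-_{k,i}(t)=\sum_{s\in J_{k,i},\ s<t}|h_k(s)|,\qquad \Lambda^+_{k,i}(t)=\sum_{s\in J_{k,i},\ s>t}|h_k(s)|.$$
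These are the areas of the parts of the lobe on the two sides of $t$.

\begin{Th}\label{th-comparison}
Let $\lambda>0$ and $0\le k\le n-1$. Suppose that
$$D_{l,j}<\lambda P_{l,j}\qquad\text{for all } k\le l\le n-1,\ 0\le j\le l.$$
Let $(u,v,w)$ be the normalized type of a layer in $H_{k,i}$, where $0\le i\le k$, and let $t\in J_{k,i}$ satisfy $v\ge\lambda|h_k(t)|$. Then $k\le n-2$, and with $p_i$ as in Proposition \ref{prop-lobes}(ii) we have:
\begin{itemize}
\item[(a)] if $t\le p_i$, then $u\ge\lambda\Lambda^-_{k,i}(t)$;
\item[(b)] if $t\ge p_i$, then $w\ge\lambda\Lambda^+_{k,i}(t)$.
\end{itemize}
\end{Th}
\begin{proof}
We use descending induction on $k$. The case $k=n-1$ cannot occur, since then $v\le D_{n-1,i}<\lambda P_{n-1,i}=\lambda|h_{n-1}(t)|$. Let $k\le n-2$. By the induction hypothesis, there is no layer in any $H_{k+1,j}$ whose normalized type $(\tilde u,\tilde v,\tilde w)$ satisfies
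\begin{equation}\label{equ-forbidden}
\tilde u<\lambda\Lambda^-_{k+1,j}(s),\qquad \tilde v\ge\lambda|h_{k+1}(s)|,\qquad \tilde w<\lambda\Lambda^+_{k+1,j}(s)
\end{equation}
for some $s\in J_{k+1,j}$.

Let $V\subset U\subset H_{k,i}$ be the given layer. Put $g(s)=\lambda(-1)^ih_k(s)$. By Proposition \ref{prop-lobes},
$$g(p_{i-1})=-\lambda P_{k,i-1},\qquad g(p_i)=\lambda P_{k,i},\qquad g(p_{i+1})=-\lambda P_{k,i+1}.$$

(a) Apply Proposition \ref{prop-filtrations} to the $S_k$-module $L=H_{k,i}/V$, and put $\rho_a=|X^aL'/X^{a+1}L'|$. The submodule $(U/V)'$ of $L'$ lies in $\ker X$, so $\rho_0\ge v$. Since $u+v=|L|=\sum_{a\ge0}\rho_a$, we get $u\ge\sum_{a\ge1}\rho_a$. It is therefore enough to show that
$$\rho_a\ge g(t-a)\qquad\text{whenever } a\ge0 \text{ and } t-a\in J_{k,i}.$$
This holds for $a=0$. Suppose that it first fails at some $a\ge1$, and put $s=t-a+1$. Then
\begin{equation}\label{equ-fail-a}
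\rho_{a-1}\ge g(s),\qquad\rho_a<g(s-1).
\end{equation}
We have $p_{i-1}<s\le p_i$, that is, $s\in J_{k+1,i}$. On this interval $\lambda|h_{k+1}|$ is the first difference of $g$. Hence
\begin{align*}
\lambda\Lambda^-_{k+1,i}(s)&=\lambda P_{k,i-1}+g(s-1),\\
\lambda|h_{k+1}(s)|&=g(s)-g(s-1),\\
\lambda\Lambda^+_{k+1,i}(s)&=\lambda P_{k,i}-g(s).
\end{align*}
The module $L'/XL'$ is a quotient of $\coker(X\mid H'_{k,i})$, and the latter is a submodule of $H_{k+1,i}$ by \eqref{equ-exact}. Take the preimages of $G_{a-1}\subset G_a$ in this submodule. By Propositions \ref{prop-filtrations} and \ref{prop-sections}(i), they form a layer in $H_{k+1,i}$ of normalized type
$$\big(D_{k,i-1}+\rho_a,\ \ \rho_{a-1}-\rho_a,\ \ D_{k,i}-\rho_{a-1}\big).$$
We know that $D_{k,i-1}\le\lambda P_{k,i-1}$ and $D_{k,i}<\lambda P_{k,i}$. Together with \eqref{equ-fail-a}, this shows that the layer satisfies \eqref{equ-forbidden}, a contradiction.

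(b) Now apply Proposition \ref{prop-filtrations} to $L=U$, and define $\rho_a$ by the same formula. Since $XU'\subset V'$, we again have $\rho_0\ge v$, and so $w\ge\sum_{a\ge1}\rho_a$. It is enough to show that $\rho_a\ge g(t+a)$ whenever $a\ge0$ and $t+a\in J_{k,i}$. Suppose that this first fails at some $a\ge1$, and put $s=t+a$. Then
\begin{equation}\label{equ-fail-b}
\rho_{a-1}\ge g(s-1),\qquad\rho_a<g(s).
\end{equation}
This time $p_i<s\le p_{i+1}$, so $s\in J_{k+1,i+1}$ and
\begin{align*}
\lambda\Lambda^-_{k+1,i+1}(s)&=\lambda P_{k,i}-g(s-1),\\
\lambda|h_{k+1}(s)|&=g(s-1)-g(s),\\
\lambda\Lambda^+_{k+1,i+1}(s)&=\lambda P_{k,i+1}+g(s).
\end{align*}
The kernel of $X$ on $L'$ is a submodule of $\ker(X\mid H'_{k,i})$, and the latter is a quotient of $H_{k+1,i+1}$ by \eqref{equ-exact}. The preimages of $E_a\subset E_{a-1}$ form a layer in $H_{k+1,i+1}$ of normalized type
$$\big(D_{k,i}-\rho_{a-1},\ \ \rho_{a-1}-\rho_a,\ \ D_{k,i+1}+\rho_a\big).$$
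By \eqref{equ-fail-b} and the inequalities $D_{k,i}<\lambda P_{k,i}$ and $D_{k,i+1}\le\lambda P_{k,i+1}$, this layer satisfies \eqref{equ-forbidden}. This contradiction completes the proof.
\end{proof}

\begin{Cor}\label{cor-area}
Let $\lambda>0$ and $0\le i\le k\le n-2$. Suppose that $D_{l,j}\le\lambda P_{l,j}$ for all $l\ge k$ and all $j$, and that $D_{k,i}=\lambda P_{k,i}$. Then
$$|H_{k,i}|\ge\lambda\big(\Lambda_{k,i}-(n^2+3)P_{k,i}\big).$$
\end{Cor}
\begin{proof}
Take a layer in $H_{k,i}$ of normalized type $(u,v,w)$ with $v=\lambda P_{k,i}$. The points of $J_{k,i}$ at which $|h_k|=P_{k,i}$ form an interval $[a,b]$ containing $p_i$. Since $h_{k+1}$ has at most $n^2$ zeros in $T$, we have $b-a\le n^2$.

If $a-1\in J_{k,i}$, then $v>\lambda|h_k(a-1)|$. So Theorem \ref{th-comparison}(a) applies with $t=a-1$ and with any number slightly larger than $\lambda$ in place of $\lambda$. It gives $u\ge\lambda\Lambda^-_{k,i}(a-1)$. In the same way $w\ge\lambda\Lambda^+_{k,i}(b+1)$ if $b+1\in J_{k,i}$. In all cases, $u+w$ is at least $\lambda$ times the sum of $|h_k|$ over $J_{k,i}\setminus[a-1,b+1]$. This sum omits at most $n^2+3$ terms of $\Lambda_{k,i}$.
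\end{proof}

\section{Main results}\label{sec-main}

\begin{Th}\label{th-module}
For each $n\ge2$ there is a constant $C_n$ with the following property. Let $K$ be a field of characteristic zero, let $N\neq0$ be a module of finite length over $K[x_1,\ldots,x_n]$, and let $z=z(N)$ be as in Definition \ref{def-z}. Then
$$\frac{D(N)}z\le c_n\left(\Big(\frac{\ell(N)}z\Big)^{1/n}+C_n\right)^{n-1}.$$
\end{Th}
\begin{proof}
Put $\gamma_{-1}=(\ell(N)/z)^{1/n}$ and
$$\gamma_k=\max_{0\le i\le k}\big(D_{k,i}/\beta_{k,i}\big)^{1/(n-1-k)}\qquad(0\le k\le n-2).$$
We prove by descending induction on $k=n-2,\ldots,0$ that
\begin{equation}\label{equ-gamma}
\gamma_{k-1}\ge\gamma_k-O(1).
\end{equation}
Since $D_{0,0}=D(N)/z$ and $\beta_{0,0}=c_n$, the case $k=0$ is the theorem.

Fix $k$, and write $\gamma=\gamma_k$ and $d=n-1-k\ge1$. We may assume that $\gamma$ exceeds any given constant depending on $n$, since otherwise \eqref{equ-gamma} is trivial. By induction, $\gamma_l\le\gamma+O(1)$ for $k<l\le n-2$. For an integer $m\in[\gamma/2,\gamma]$ consider the corresponding lobes, and put
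$$\lambda=\max_{0\le i\le k}D_{k,i}/P_{k,i}.$$
There is a constant $\kappa>0$, depending only on $n$, such that for every such $m$
$$\lambda\ge\Big(\frac\gamma m\Big)^{d}\Big(1-\frac\kappa\gamma\Big),\qquad
\frac{D_{l,j}}{P_{l,j}}\le\Big(\frac\gamma m\Big)^{d-1}\Big(1+\frac\kappa\gamma\Big)\quad(l>k,\ 0\le j\le l).$$
Indeed, the first inequality and the cases $l\le n-2$ of the second follow from Proposition \ref{prop-asymptotics}, because $\gamma/m\ge1$ and $n-1-l\le d-1$. For $l=n-1$ we have $D_{l,j}/P_{l,j}\le1$ by Proposition \ref{prop-sections}(ii).

Now choose $m=\lfloor\gamma-3\kappa\rfloor$. Then $(\gamma/m)(1-\kappa/\gamma)\ge1+\kappa/\gamma$. It follows that $\lambda\ge1$, and that $D_{l,j}\le\lambda P_{l,j}$ for all $l\ge k$ and all $j$. Take $i$ with $D_{k,i}=\lambda P_{k,i}$. By Propositions \ref{prop-lobes}(iii) and \ref{prop-asymptotics} we have $P_{k,i}=O(\Lambda_{k,i}/m)$. So Corollary \ref{cor-area} gives
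$$|H_{k,i}|\ge\Lambda_{k,i}\big(1-O(1/m)\big).$$
If $k=0$, this says that $\gamma_{-1}^n\ge m^n(1-O(1/m))$. If $k\ge1$, then by Propositions \ref{prop-sections}(i) and \ref{prop-lobes}(iii) it says that
$$D_{k-1,i-1}+D_{k-1,i}\ge(P_{k-1,i-1}+P_{k-1,i})\big(1-O(1/m)\big).$$
Hence for some $0\le j\le k-1$ we have
$$D_{k-1,j}\ge P_{k-1,j}\big(1-O(1/m)\big)\ge\beta_{k-1,j}\,m^{d+1}\big(1-O(1/m)\big).$$
In both cases $\gamma_{k-1}\ge m-O(1)\ge\gamma-O(1)$, which is \eqref{equ-gamma}.
\end{proof}

By Example \ref{ex-ci} we obtain the following.

\begin{Cor}[Dilworth number of a local complete intersection]\label{cor-ci}
Let $K$ have characteristic zero, and let $Q=K[[x_1,\ldots,x_n]]/(f_1,\ldots,f_n)$ have finite length $\mu$. Then every ideal of $Q$ can be generated by at most $c_n(\mu^{1/n}+C_n)^{n-1}$ elements.
\end{Cor}

For the lower bound in our main theorem one can quote Khovanskii's result that \eqref{equ-Petrovsky} is sharp. To keep the paper self-contained we include a simple example of the same kind as those in \cite{Khovanskii}.

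\begin{Ex}\label{ex-sharp}
Let $m\ge3$ be odd and put $s=(n-2)(m-1)/2$. Define
$$f_i=\prod_{j=0}^{m-1}(x_i-jx_n)\quad(i<n),\qquad
f_n=\prod_{j=1}^{m}\Big(x_1+\cdots+x_{n-1}-\big(s+j-\tfrac12\big)x_n\Big).$$
The common complex zeros of $f_1,\ldots,f_{n-1}$ form the lines through the points $(a,1)$ with $a\in\{0,\ldots,m-1\}^{n-1}$, and $f_n(a,1)\ne0$. So $\mu(f)=m^n$.

Since $m$ is odd, each of these lines contains exactly one real preimage of $(0,\ldots,0,1)$. The Jacobian determinant is a form of even degree, so its sign at this preimage is its sign at $(a,1)$. By Euler's identity its value at $(a,1)$ is $mf_n(a,1)\prod_{i<n}\frac{\partial f_i}{\partial x_i}(a,1)$. This number has sign $(-1)^\sigma\sign f_n(a,1)$, where $\sigma=a_1+\cdots+a_{n-1}$. The sign depends only on $\sigma$. It is constant for $s\le\sigma\le s+m$ and alternates on each side of this range.

Let $\nu_\sigma$ be the number of points $a$ with a given $\sigma$. Then $\nu_\sigma\le m^{n-2}$, and $\nu_\sigma$ is monotone on each side of $(n-1)(m-1)/2$, which lies in the above range. So each of the two alternating sums has absolute value at most $m^{n-2}$. Using \eqref{equ-spline} we conclude that
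$$|\deg f|\ge\sum_{\sigma=s}^{s+m-1}\nu_\sigma-2m^{n-2}=h_0\Big(\frac{n(m-1)}2\Big)-2m^{n-2}=c_nm^{n-1}+O(m^{n-2}).$$
\end{Ex}

\begin{Th}\label{th-main}
Let $n\ge2$. Every smooth germ $f:(\R^n,0)\to(\R^n,0)$ of finite multiplicity satisfies
$$|\deg f|\le c_n\big(\mu(f)^{1/n}+C_n\big)^{n-1}.$$
The constant $c_n$ cannot be decreased. More precisely,
$$\max\{|\deg f|\ :\ \mu(f)\le\mu\}=c_n\mu^{1-1/n}+O(\mu^{1-2/n}).$$
\end{Th}
\begin{proof}
The inequality follows from Proposition \ref{prop-anisotropic} and Corollary \ref{cor-ci}. For the lower bound, apply Example \ref{ex-sharp} to the largest odd $m$ with $m^n\le\mu$.
\end{proof}

By \cite{KW}, the local $\mathbb{A}^1$-Brouwer degree of a polynomial map $\mathbb{A}^n\to\mathbb{A}^n$ with an isolated zero at the origin is the class of its EKL form. So the next statement restricts the forms which can occur as local degrees.

\begin{Cor}[Hyperbolic summands of EKL forms]\label{cor-forms}
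Over a field of characteristic zero, the anisotropic part of an EKL form of rank $\mu$ in $n\ge2$ variables has dimension at most $c_n(\mu^{1/n}+C_n)^{n-1}$. If the field can be ordered, then the constant $c_n$ cannot be decreased.
\end{Cor}
\begin{proof}
The bound again follows from Proposition \ref{prop-anisotropic} and Corollary \ref{cor-ci}. The maps in Example \ref{ex-sharp} are defined over $\Q$, so their EKL forms have signature $\deg f$ over every ordered field. The absolute value of the signature is a lower bound for the dimension of the anisotropic part.
\end{proof}

\begin{Cor}[Euler characteristic of real Milnor fibers]
Let $g:(\R^n,0)\to(\R,0)$, $n\ge2$, be an analytic germ with a critical point of finite Milnor number $\mu$. Let $F$ be the intersection of a small closed ball with the level set $g=\varepsilon$, where $\varepsilon\ne0$ is sufficiently small. Then
$$|\chi(F)-1|\le c_n\big(\mu^{1/n}+C_n\big)^{n-1}.$$
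\end{Cor}
\begin{proof}
By a formula of Khimshiashvili \cite{Khimshiashvili} (see also \cite{Arnold}) we have $|\chi(F)-1|=|\deg\nabla g|$. Apply Theorem \ref{th-main} to the gradient $\nabla g$.
\end{proof}

\begin{Rem}
Theorem \ref{th-main} shows that, for odd $m$, all germs with $\mu(f)\le m^n$ satisfy \eqref{equ-Petrovsky} up to an error $O(m^{n-2})$. We do not know whether this error can be removed. In our proof it arises from the terms near the top of a lobe, which are discarded in Corollary \ref{cor-area}.
\end{Rem}

\end{document}
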